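\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\dist}{dist}

\title[Lacunary maximal operators for cubes]{On the lacunary maximal operator for cubes in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Restrict the centered maximal operator over cubes in $\R^n$ to the side lengths $a^k$, $k\in\Z$. We prove that its weak type $(1,1)$ constant tends to infinity with $n$ if no power of $a$ is an integer. For rational, noninteger $a$, the known upper bound $O(\log n)$ is attained up to a factor $\sqrt{\log\log n}$. When a power of $a$ is an integer, as in the dyadic case, we improve that bound to $O(\log\log n)$.
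\end{abstract}

\maketitle

\section{Introduction}

The covering arguments that yield the Hardy--Littlewood maximal theorem in $\R^n$ give constants growing exponentially with $n$. The true size of these constants has been studied for more than forty years, and the weak type $(1,1)$ inequality is the least understood case.

In 1983, E.~M.~Stein and J.-O.~Str\"omberg \cite{SS} proved that the weak type constant of the centered maximal operator is $O(n\log n)$ for every symmetric convex body, and $O(n)$ for the Euclidean ball. The bound for the ball was recently lowered to $O(\sqrt n\log n)$ in \cite{SpSt}, and then to $O(\log\log n)$ in \cite{WYZZZ}. For the cube, J.~Bourgain \cite{B2} obtained dimension-free $L^p$ estimates for all $p>1$, whereas J.~M.~Aldaz \cite{Al} showed that the weak type constant is unbounded. Quantitative lower bounds are found in \cite{Au,IS}. These three papers exploit a large number of cubes of comparable size.

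More can be said when the dilation parameter runs over a lacunary sequence. In 1986, Bourgain \cite{B1} and A.~Carbery \cite{Ca} proved dimension-free $L^p$ bounds in this situation, for all $p>1$ and all symmetric convex bodies. At $p=1$, M.~T.~Men\'arguez and F.~Soria \cite{MS} obtained the bound $O(\log n)$. A.~Naor and T.~Tao \cite{NT} extended it to a class of metric measure spaces and showed that it is optimal in that class. This leads to two questions about the cube. Does the lacunary theorem of Bourgain and Carbery have a dimension-free weak type endpoint? If not, is $\log n$ the correct order of growth?

We answer the first question in the negative. The answer to the second turns out to depend on the arithmetic of the side lengths.

Let $Q_s=[-s/2,s/2]^n$, and for $f\in L^1(\R^n)$ and a nonempty set $\cR\subset(0,\infty)$ write
\[
A_sf(x)=\frac1{s^n}\int_{x+Q_s}f(y)\,dy,\qquad M_{\cR}f(x)=\sup_{s\in\cR}A_s|f|(x).
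\]
We denote by $C_n(\cR)$ the smallest constant for which
\[
\big|\{x\in\R^n: M_{\cR}f(x)>\lambda\}\big|\le\frac{C_n(\cR)}{\lambda}\,\|f\|_1,\qquad \lambda>0,\quad f\in L^1(\R^n).
\]
For $a>1$ we set $\cR_a=\{a^k:k\in\Z\}$. By a power of $a$ we mean $a^k$ with $k$ a positive integer.

\begin{theorem}\label{thm1}
Let $a>1$ and $n\ge3$. The positive constants $c_a$ and $K_a$ below depend only on $a$.

\emph{(a)} If no power of $a$ is an integer, then $C_n(\cR_a)\to\infty$ as $n\to\infty$.

\emph{(b)} If some power of $a$ is rational but not an integer, then
\[
c_a\,\frac{\log n}{\sqrt{\log\log n}}\le C_n(\cR_a)\le K_a\log n .
\]

\emph{(c)} If some power of $a$ is an integer, then $C_n(\cR_a)\le K_a\log\log n$.
\end{theorem}

The upper estimate in (b) is that of \cite{MS}. Thus this estimate is almost sharp for $a=3/2$, while for $a=2$ it can be replaced by its logarithm.

Parts (a) and (c) are instances of a result about arbitrary sets of side lengths. We say that $s$ divides $s'$ if $s'/s$ is an integer. A subset of $(0,\infty)$ is a \emph{chain} if of any two of its elements one divides the other, and an \emph{antichain} if no element divides another. The \emph{width} of $\cR$ is the supremum of the cardinalities of the finite antichains contained in $\cR$.

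\begin{theorem}\label{thm2}
There are absolute constants $c,C>0$ such that the following holds. If $\cR$ has finite width $w$, then
\begin{equation}\label{lower}
\liminf_{n\to\infty}C_n(\cR)\ge c\,\frac{w}{\sqrt{\log(2w)}}
\end{equation}
and
\begin{equation}\label{upper}
C_n(\cR)\le C\,w\,\min\big(\log\log n,\ \log(2\,\#\cR)\big),\qquad n\ge3 .
\end{equation}
If the width of $\cR$ is infinite, then $C_n(\cR)\to\infty$.
\end{theorem}

For a finite set $\cR$, the quantity $\sup_nC_n(\cR)$ therefore equals the width of $\cR$, up to factors logarithmic in $\#\cR$. Two points are not settled here. We do not know whether $C_n(\cR)$ is bounded in $n$ for an infinite chain such as $\cR_2$, nor whether the factor $\sqrt{\log\log n}$ in Theorem \ref{thm1}(b) is needed.

The paper is organized in the following way. In Section \ref{prelim} we collect some elementary facts and prove an $L^2$ maximal inequality for products of multipliers. Both theorems will follow from Propositions \ref{anti}, \ref{loc} and \ref{chain}. The first of these, in Section \ref{sec-anti}, gives the lower bounds. To each side length in an antichain we attach a frequency which is annihilated by all the other averages, and this makes the averages of a suitable function independent. Proposition \ref{loc}, in Section \ref{sec-loc}, reduces the upper bounds to side lengths in an interval $[r,4nr)$. It is a special case of the localization theorem in \cite{NT}, and we include a short proof. Finally, Section \ref{sec-chain} contains Proposition \ref{chain}, which says that a chain with $N$ elements has weak type constant $O(\log(2N))$ in every dimension.

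\section{Preliminaries}\label{prelim}

The letters $c$ and $C$ stand for positive absolute constants whose values may vary. In particular, they never depend on $n$. The notation $X\lesssim Y$ or $Y\gtrsim X$ abbreviates $X\le CY$, and $X\simeq Y$ means that $X\lesssim Y\lesssim X$.

We use the Fourier transform with kernel $e^{-2\pi i\theta\cdot x}$ and write $\tau(D)$ for the operator with multiplier $\tau(\theta)$. The multiplier of $A_s$ is $\prod_{i=1}^n\sinc(s\theta_i)$, where $\sinc x=\sin(\pi x)/(\pi x)$.

The constant $C_n(\cR)$ is increasing in $\cR$ and invariant under dilations of $\cR$. It also satisfies
\begin{equation}\label{sub}
C_n(\cR\cup\cR')\le C_n(\cR)+C_n(\cR'),\qquad 1\le C_n(\cR)\le\#\cR .
\end{equation}
For the empty set we let $M_\emptyset f=0$ and $C_n(\emptyset)=0$. Each set $\{A_s|f|>\lambda\}$ is open, so a compact subset of $\{M_{\cR}f>\lambda\}$ is covered by finitely many of them. Hence $C_n(\cR)$ is the supremum of the constants of the finite subsets of $\cR$.

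For an integer $m\ge2$ we shall need the normalized Dirichlet kernel
\[
D_m(x)=\frac1m\sum_{l=0}^{m-1}e^{\pi i(2l-m+1)x}=\frac{\sin(\pi mx)}{m\sin(\pi x)} .
\]
It takes values in $[-1,1]$, and has period $1$ for odd $m$ and period $2$ for even $m$.

\begin{lemma}\label{dir}
Let $m\ge2$ and $x\in\R$.

\emph{(a)} $1-D_m(x)\lesssim\min(1,m|x|)^2$.

\emph{(b)} $1-D_m(x)^2\gtrsim\min\big(1,m\dist(x,\Z)\big)^2$.
\end{lemma}

\begin{proof}
Part (a) follows from $1-\cos y\le\min(2,y^2/2)$. In (b) we can assume that $0\le x\le1/2$. If $mx\ge3/4$, then $|D_m(x)|\le1/(2mx)\le2/3$. Otherwise
\[
1-D_m(x)^2=\frac2{m^2}\sum_{l,l'=0}^{m-1}\sin^2\big(\pi(l-l')x\big)\gtrsim\frac{x^2}{m^2}\sum_{l,l'=0}^{m-1}(l-l')^2\gtrsim m^2x^2 . \qedhere
\]
\end{proof}

The proof of the next lemma is based on G.-C.~Rota's martingale representation of products of Markov operators \cite{Ro}.

\begin{lemma}\label{L2}
For $1\le j\le N$, let $\tau_j:\R^n\to[-1,1]$ and $\alpha_j:\R^n\to[0,1]$ be continuous, and assume that $1-\alpha_j$ is the Fourier transform of a symmetric probability measure. Set $R_j=\tau_1\cdots\tau_j$ and $S_j=\alpha_1+\dots+\alpha_j$. If for some $B\ge1$ and all $j$
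\begin{equation}\label{hyp}
1-\tau_j\le B\alpha_j\qquad\text{and}\qquad R_j^2\le Be^{-S_j/B},
\end{equation}
then
\[
\Big\|\max_j|R_j(D)g|\Big\|_2\le K\|g\|_2,\qquad g\in L^2(\R^n),
\]
where $K$ depends only on $B$.
\end{lemma}

\begin{proof}
Let $\varepsilon=1/(8B)$ and $P_j=\prod_{i\le j}(1-\varepsilon\alpha_i)$, with $P_0=R_0=1$ and $S_0=0$. Since $1-\varepsilon\alpha_i\ge e^{-2\varepsilon\alpha_i}$, we have
\[
P_{j-1}^2-P_j^2\ge\varepsilon\alpha_jP_{j-1}^2\ge\varepsilon\alpha_j\,e^{-S_{j-1}/(2B)} .
\]
On the other hand, \eqref{hyp} gives $(R_j-R_{j-1})^2\le B^3\alpha_j^2\,e^{-S_{j-1}/B}$. We can therefore write
\[
R_j-R_{j-1}=(P_{j-1}^2-P_j^2)\,\beta_j
\]
with a bounded function $\beta_j$, taken to be $0$ where $\alpha_j=0$. Moreover,
\begin{equation}\label{CM}
\sum_{j=1}^N(P_{j-1}^2-P_j^2)\,\beta_j^2\le8B^4\sum_{j=1}^N\alpha_j\,e^{-S_{j-1}/(2B)}\lesssim B^5 .
\end{equation}
In the last step we used that $\alpha_j=S_j-S_{j-1}\le1$ to compare the sum with an integral.

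Take independent, symmetric random vectors $V_1,\dots,V_N$ on a probability space $(\Omega,\mathbb P)$, such that the law of $V_j$ has Fourier transform $1-\varepsilon\alpha_j$. On $\R^n\times\Omega$, with the measure $dx\,d\mathbb P$, define $X_0=x$ and $X_j=x+V_1+\dots+V_j$. Let $\mathbb E_j$ be the conditional expectation with respect to the $\sigma$-algebra generated by $X_j,\dots,X_N$. These $\sigma$-algebras decrease with $j$, and the measure is $\sigma$-finite on each of them. By the translation invariance of $dx$, one has for $h\in L^2(\R^n)$
\begin{equation}\label{rota}
\mathbb E_j\big[h(X_0)\big]=\big(P_j(D)h\big)(X_j),\qquad
\int_\Omega\mathbb E_j\big[h(X_0)\big]\,d\mathbb P=P_j^2(D)h .
\end{equation}

Now set $g_j=\beta_j(D)g$ and $d_j=(\mathbb E_{j-1}-\mathbb E_j)[g_j(X_0)]$, and let $F=\sum_1^Nd_j$. The $d_j$ are orthogonal, so that \eqref{rota} and \eqref{CM} imply
\[
\|F\|_2^2=\sum_j\int(P_{j-1}^2-P_j^2)\,\beta_j^2\,|\widehat g|^2\,d\theta\lesssim B^5\|g\|_2^2 .
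\]
Using \eqref{rota} once more, we get
\[
R_k(D)g-g=\int_\Omega\sum_{j\le k}d_j\,d\mathbb P=\int_\Omega(F-\mathbb E_kF)\,d\mathbb P .
\]
The lemma now follows from Doob's inequality $\|\max_k|\mathbb E_kF|\|_2\le2\|F\|_2$ and Jensen's inequality.
\end{proof}

\section{The case of antichains}\label{sec-anti}

This section contains the proofs of all the lower bounds. As in \cite{Al,Au}, we test the operator on a tensor product of periodic factors and use normal approximation. Our choice of factors is different.

\begin{proposition}\label{anti}
Let $s_1,\dots,s_N>0$ with $N\ge2$, and let $0<\delta\le1$. Assume that there are vectors $\theta^1,\dots,\theta^N\in\R^d$ for which the functions $\kappa_j(s)=\prod_{i=1}^d\sinc(s\theta^j_i)$ satisfy
\begin{equation}\label{private}
|\kappa_j(s_j)|\ge\delta\qquad\text{and}\qquad\kappa_j(s_k)=0\quad\text{for }k\ne j .
\end{equation}
Then for all $n\ge C\,d\,\delta^{-2}N\log N$
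\[
C_n(\{s_1,\dots,s_N\})\gtrsim\frac N{\sqrt{\log N}} .
\]
\end{proposition}

\begin{proof}
We begin with a probabilistic estimate. Let $\varepsilon=\varepsilon_0\delta$, where $\varepsilon_0>0$ is a small absolute constant. On the torus $(\R/\Z)^M$, with Haar probability measure $\mathbb P$, consider the function
\[
L(\varphi)=\prod_{l=1}^M\big(1+\varepsilon\cos2\pi\varphi_l\big)
\]
and the probability measure $d\mathbb Q=L\,d\mathbb P$. Under $\mathbb Q$, the variables $\log(1+\varepsilon\cos2\pi\varphi_l)$ are independent, identically distributed and $O(\varepsilon)$. A Taylor expansion shows that their mean is $\mu=\varepsilon^2/4+O(\varepsilon^3)$ and their variance is $\varepsilon^2/2+O(\varepsilon^3)$. Choose
\[
M=\lceil\mu^{-1}\log N\rceil\simeq\varepsilon^{-2}\log N .
\]
Then $\log L$ has $\mathbb Q$-mean $M\mu\in[\log N,\log N+1]$ and variance comparable to $\log N$. By the Berry--Esseen theorem, its distribution function differs by $O(M^{-1/2})$ from that of the normal law with the same mean and variance. Consequently,
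\[
\mathbb Q\{M\mu<\log L\le M\mu+1\}\ge\frac{c-C\varepsilon}{\sqrt{\log N}}\gtrsim\frac1{\sqrt{\log N}},
\]
provided $\varepsilon_0$ is small enough. In this set $N<L\le e^2N$. Thus $p:=\mathbb P\{L>N\}$ satisfies
\begin{equation}\label{p}
\frac1{N\sqrt{\log N}}\lesssim p\le\frac1N,
\end{equation}
the second inequality being Chebyshev's.

The assumption on $n$ ensures that $n\ge NMd$. We can then select, among the coordinates of $x\in\R^n$, disjoint blocks $x_{j,l}\in\R^d$ with $1\le j\le N$ and $1\le l\le M$. Define
\[
F(x)=\prod_{j=1}^N\prod_{l=1}^M\Big(1+\frac{\varepsilon}{\kappa_j(s_j)}\cos\big(2\pi\theta^j\cdot x_{j,l}\big)\Big).
\]
This function is positive, since $\varepsilon<\delta$. The operator $A_s$ acts separately in each block, where it multiplies the cosine by $\kappa_j(s)$. Because of \eqref{private},
\[
A_{s_j}F(x)=L\big(\varphi^j(x)\big),\qquad\text{where}\quad\varphi^j(x)=\big(\theta^j\cdot x_{j,l}\bmod 1\big)_{l=1}^M .
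\]

No $\theta^j$ is zero, since $\kappa_j$ has a zero, and the blocks are disjoint. Thus every nontrivial character of $(\R/\Z)^{NM}$, composed with the map $(\varphi^1,\dots,\varphi^N)$, is a nontrivial character of $\R^n$. It follows that the image under this map of the normalized Lebesgue measure in $Q_R$ converges weakly to the Haar measure as $R\to\infty$.

Take $f_R=F\chi_{Q_R}$. Then $R^{-n}\|f_R\|_1\to1$, and $A_{s_j}f_R=A_{s_j}F$ in $Q_{R-s_j}$. Since the set $\{L>N\}$ is open, we conclude from \eqref{p} that
\[
\liminf_{R\to\infty}R^{-n}\,\Big|\Big\{\max_jA_{s_j}f_R>N\Big\}\Big|\ge1-(1-p)^N\ge\frac{Np}2\gtrsim\frac1{\sqrt{\log N}} .
\]
The proposition follows, with $\lambda=N$ in the definition of the weak type constant.
\end{proof}

Suppose now that $\{s_1,\dots,s_N\}$ is an antichain with $N\ge2$, and let $\theta^j\in\R^{N-1}$ have the coordinates $1/s_k$, $k\ne j$. For $k\ne j$ the product $\kappa_j(s_k)$ contains the factor $\sinc1=0$. Further, $\kappa_j(s_j)=\prod_{k\ne j}\sinc(s_j/s_k)\ne0$, because none of the quotients is an integer. So \eqref{private} holds for some $\delta>0$. This proves \eqref{lower}, the case $w=1$ being contained in \eqref{sub}, and also the last statement of Theorem \ref{thm2}. If no power of $a$ is an integer, $\cR_a$ is an infinite antichain, and we obtain Theorem \ref{thm1}(a).

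For the lower estimate in Theorem \ref{thm1}(b), we need a more economical choice of $\theta^j$. Since $\cR_{a^k}\subset\cR_a$, we may assume that $a=u/v$ with coprime integers $u>v\ge2$. Let $s_j=a^j$ for $1\le j\le N$, and take
\[
\theta^j=\big(v^{j-1},a^{-j-1},a^{-j-2},\dots,a^{-N},0,\dots,0\big)\in\R^N .
\]
If $k<j$, then $s_kv^{j-1}$ is a positive integer, and if $k>j$, then $1/s_k$ is a coordinate of $\theta^j$. In both cases $\kappa_j(s_k)=0$. The number $s_jv^{j-1}=u^j/v$ has distance at least $1/v$ from $\Z$, so that
\[
|\kappa_j(s_j)|\ge\frac2{\pi u^j}\,\prod_{i=1}^\infty\sinc(a^{-i}) .
\]
The infinite product is a positive number depending only on $a$. Hence \eqref{private} holds with $\delta=c_au^{-N}$, and Proposition \ref{anti} applies as soon as $n\ge K_au^{3N}$. For large $n$ we can thus take $N\ge c_a\log n$, which gives the desired estimate. The remaining values of $n$ are covered by \eqref{sub}.

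\section{Reduction to a bounded range of scales}\label{sec-loc}

The following result is contained in \cite[Theorem 1.1]{NT}, and the use of random partitions in its proof comes from the same paper.

\begin{proposition}\label{loc}
For any $\cR\subset(0,\infty)$,
\[
C_n(\cR)\lesssim1+\sup_{r>0}C_n\big(\cR\cap[r,4nr)\big).
\]
\end{proposition}

\begin{proof}
Denote the supremum by $K$, and let $b=4n$. It suffices to consider a finite set $\cR$. After splitting it into three parts and dilating each of them, we can assume that $\cR$ is the union of the sets
\[
\cR^{(j)}=\cR\cap[b^{3j},b^{3j+1}),\qquad1\le j\le J .
\]
Let $\omega$ be uniformly distributed in $[0,b^{3J+2})^n$. For $0\le j\le J$, let $\cD_j$ be the grid of half-open cubes of side $b^{3j+2}$ having a vertex at $\omega$. These partitions of $\R^n$ are nested.

Fix $\lambda>0$ and a nonnegative $f\in L^1(\R^n)$. Define $G(\omega)$ as the set of those $x$ for which there exist $j$ and $s\in\cR^{(j)}$ such that $A_sf(x)>3\lambda$ and $x+Q_s$ is contained in a cube of $\cD_j$. For given $x$ and $s\in\cR^{(j)}$, this inclusion fails with probability at most $n/b=1/4$. By Fubini's theorem, the mean value of $|G(\omega)|$ is then at least $\frac34|\{M_{\cR}f>3\lambda\}|$. So we need only verify that for each $\omega$
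\begin{equation}\label{G}
|G(\omega)|\le(1+K)\,\frac{\|f\|_1}\lambda .
\end{equation}

Among the cubes of $\cD_0\cup\dots\cup\cD_J$ in which the mean of $f$ exceeds $\lambda$, consider the maximal ones, and let $\Omega_j$ be the union of those that belong to $\cD_j$. The sets $\Omega_j$ are disjoint, and their total measure is at most $\|f\|_1/\lambda$.

Let $x\in G(\omega)$ lie outside all the $\Omega_i$, and take $j$ and $s$ as in the definition of $G(\omega)$. The cube of $\cD_j$ which contains $x$ does not meet $\Omega_i$ for any $i\ge j$. In $x+Q_s$ we therefore have $f=f\chi_{\Omega_{j-1}}+g$, where $g$ is $f$ multiplied by the characteristic function of the complement of $\bigcup_{i\ge j-1}\Omega_i$. The mean of $g$ is at most $\lambda$ in every cube of $\cD_{j-1}$. These cubes have side $b^{3j-1}\le s/b$, and so
\[
A_sg(x)\le(1+2/b)^n\lambda\le2\lambda .
\]
It follows that $M_{\cR^{(j)}}(f\chi_{\Omega_{j-1}})(x)>\lambda$. For each $j$, this happens in a set of measure at most $K\|f\chi_{\Omega_{j-1}}\|_1/\lambda$. Summing in $j$, we get \eqref{G}.
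\end{proof}

Together with \eqref{sub}, this proposition gives the upper estimate in Theorem \ref{thm1}(b).

\section{The case of chains}\label{sec-chain}

Our remaining task is to prove the following dimension-free estimate.

\begin{proposition}\label{chain}
If $\cR$ is a chain with $N$ elements, then $C_n(\cR)\lesssim\log(2N)$.
\end{proposition}

Let us first see how it completes the proofs of the theorems. A chain has at most $1+\log_2(4n)$ elements in any interval $[r,4nr)$. Propositions \ref{loc} and \ref{chain} thus imply \eqref{upper} when $w=1$. By Dilworth's theorem \cite{Di}, a finite partially ordered set whose antichains have at most $w$ elements is the union of at most $w$ chains. Applying this to the finite subsets of $\cR$ and using \eqref{sub}, we obtain \eqref{upper} in general. If $a^k$ is an integer, then $\cR_a$ is the union of $k$ chains, and Theorem \ref{thm1}(c) follows.

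\subsection*{Transition operators and their $L^2$ theory}

Write the chain as $s_0<s_1<\dots<s_{N-1}$. By adding larger elements, we may assume that $N$ is a power of $2$. We also set $s_{-1}=s_0/2$. The quotients $m_j=s_{j+1}/s_j$, where $-1\le j\le N-2$, are integers no smaller than $2$.

The cube $Q_{s_{j+1}}$ is tiled by $m_j^n$ translates of $Q_{s_j}$. Let $T_j$ be convolution with the uniform probability measure on the set of their centers. Then
\begin{equation}\label{markov}
A_{s_{j+1}}=T_jA_{s_j},
\end{equation}
and $T_j$ is self-adjoint, with multiplier
\[
t_j(\theta)=\prod_{i=1}^nD_{m_j}(s_j\theta_i).
\]
For $0\le l<k\le N-1$ we define $T_{l,k}=T_{k,l}=T_lT_{l+1}\cdots T_{k-1}$, and $T_{k,k}$ is the identity.

\begin{lemma}\label{max}
For each $b\in\{0,\dots,N-1\}$ and $g\in L^2(\R^n)$,
\[
\Big\|\max_{0\le k\le N-1}|T_{b,k}\,g|\Big\|_2\lesssim\|g\|_2 .
\]
\end{lemma}

\begin{proof}
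We want to apply Lemma \ref{L2}. The obvious choice $\alpha_j=1-t_j^2$ does not work, since $t_j$ takes the value $-1$ when $m_j$ is even. We shall see that some earlier factor then has modulus bounded away from $1$.

Let $0\le j\le N-2$. If $m_j$ is odd, set $j^*=j$. If $m_j$ is even, let $j^*$ be the largest index smaller than $j$ for which $m_{j^*}$ is even; it exists because $m_{-1}=2$. Define
\[
\alpha_j=1-\prod_{k=j^*}^jt_k^2 .
\]
Then $0\le\alpha_j\le1$, and $1-\alpha_j$ is the Fourier transform of a symmetric probability measure. We claim that
\begin{equation}\label{first}
1-t_j\lesssim\alpha_j .
\end{equation}

Consider first one coordinate $\xi\in\R$, and write $e_k=\min(1,m_k\dist(s_k\xi,\Z))$. We verify that
\begin{equation}\label{oned}
1-D_{m_j}(s_j\xi)\lesssim\sum_{k=j^*}^je_k^2 .
\end{equation}
For odd $m_j$ this is Lemma \ref{dir}(a), since $D_{m_j}$ has period $1$. Let $m_j$ be even. The left-hand side of \eqref{oned} is at most $2$, so we can assume that $e_k<1/2$ for $j^*\le k\le j$. Denote by $z_k$ the integer closest to $s_k\xi$. For $j^*\le k<j$ we have $|s_{k+1}\xi-m_kz_k|=e_k<1/2$, which means that $z_{k+1}=m_kz_k$. Hence $z_j$ is a multiple of $m_{j^*}$ and thus even. Since $D_{m_j}$ has period $2$, Lemma \ref{dir}(a) gives $1-D_{m_j}(s_j\xi)\lesssim e_j^2$, and \eqref{oned} is proved.

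Next, set
\[
\Sigma(\theta)=\sum_{k=j^*}^j\sum_{i=1}^n\big(1-D_{m_k}(s_k\theta_i)^2\big).
\]
For numbers $y_i\in[-1,1]$ one has $1-\prod y_i\le\sum(1-y_i)$. From \eqref{oned} and Lemma \ref{dir}(b) we therefore get $1-t_j\lesssim\min(1,\Sigma)$. But $\alpha_j\ge1-e^{-\Sigma}\gtrsim\min(1,\Sigma)$, and \eqref{first} follows.

To obtain the second condition in \eqref{hyp}, let $J\subset\{0,\dots,N-2\}$ be a set of consecutive integers. We have
\[
\alpha_j\le\min\Big(1,\ \sum_{k=j^*}^j(1-t_k^2)\Big).
\]
Consider the intervals $[j^*,j]$ with $j\in J$ and $m_j$ even. No index belongs to more than two of them, and all of them except possibly the first have their endpoints in $J$. Taking also the odd $m_j$ into account, we find that $\sum_J\alpha_j\le1+3\sum_J(1-t_j^2)$. Consequently,
\begin{equation}\label{second}
\prod_{j\in J}t_j^2\le\exp\Big(-\sum_{j\in J}(1-t_j^2)\Big)\le2\exp\Big(-\frac13\sum_{j\in J}\alpha_j\Big).
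\end{equation}

In view of \eqref{first} and \eqref{second}, Lemma \ref{L2} applies with an absolute constant $B$ to the sequence $t_b,t_{b+1},\dots,t_{N-2}$, and also to the sequence $t_{b-1},t_{b-2},\dots,t_0$. This takes care of $k>b$ and $k<b$, respectively.
\end{proof}

\subsection*{An energy estimate}

For sequences $g=(g_k)_0^{N-1}$ and $h=(h_k)_0^{N-1}$ of real-valued functions in $L^2(\R^n)$, define the symmetric bilinear form
\[
\cE(g,h)=\sum_{k,l=0}^{N-1}\langle g_k,T_{k,l}h_l\rangle .
\]
It is positive semidefinite. Indeed, fix $\theta$, take orthonormal vectors $Z_0,\dots,Z_{N-1}$, and let $Y_0=Z_0$ and
\[
Y_{k+1}=t_k(\theta)\,Y_k+\sqrt{1-t_k(\theta)^2}\;Z_{k+1}.
\]
The values at $\theta$ of the multipliers of the $T_{k,l}$ form the Gram matrix of the $Y_k$, so the assertion follows from Plancherel's theorem. In particular,
\begin{equation}\label{CS}
\cE(g,h)^2\le\cE(g,g)\,\cE(h,h).
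\end{equation}

\begin{lemma}\label{energy}
Let a set $E$ of finite measure be the disjoint union of measurable sets $E_0,\dots,E_{N-1}$, and let $h_k=\chi_{E_k}$. Then
\[
\cE(h,h)\lesssim\log(2N)\,|E| .
\]
\end{lemma}

\begin{proof}
For a set $J$ of indices, write $E_J=\bigcup_{k\in J}E_k$. Since the $E_k$ are disjoint,
\[
\Big|\Big\langle\sum_{k\in J}T_{b,k}h_k,\,g\Big\rangle\Big|\le\int_{E_J}\max_k|T_{b,k}\,g|\,dx
\]
for any $b$ and any $g\in L^2(\R^n)$. Lemma \ref{max} then shows that
\begin{equation}\label{dual}
\Big\|\sum_{k\in J}T_{b,k}h_k\Big\|_2\lesssim|E_J|^{1/2}.
\end{equation}

The diagonal terms of $\cE(h,h)$ add up to $|E|$. Given $l<k$, there is exactly one dyadic subinterval $I$ of $\{0,\dots,N-1\}$ whose left half $I^-$ contains $l$ and whose right half $I^+$ contains $k$. If $b$ is the first point of $I^+$, then $T_{l,k}=T_{b,l}T_{b,k}$. By \eqref{dual}, the pairs associated with $I$ contribute
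\[
\sum_{l\in I^-}\sum_{k\in I^+}\langle h_l,T_{l,k}h_k\rangle
=\Big\langle\sum_{l\in I^-}T_{b,l}h_l,\ \sum_{k\in I^+}T_{b,k}h_k\Big\rangle\lesssim|E_I| .
\]
The sum of $|E_I|$ over the intervals $I$ of a given length is $|E|$, and there are $\log_2N$ possible lengths.
\end{proof}

\subsection*{Proof of Proposition \ref{chain}}

We borrow two classical devices from potential theory. A truncated solution is written as the potential of a positive measure, and the mass of that measure is compared with the energy of a test measure.

Let $f\in L^1(\R^n)$ be nonnegative and $\lambda>0$. Set $v_k=\min(A_{s_k}f,\lambda)$ for $0\le k\le N-1$, and
\[
\nu_0=v_0,\qquad\nu_k=v_k-T_{k-1}v_{k-1},\quad k\ge1 .
\]
We have $T_{k-1}v_{k-1}\le\lambda$, and \eqref{markov} shows that $T_{k-1}v_{k-1}\le A_{s_k}f$. Thus $0\le\nu_k\le\lambda$. The $\nu_k$ are integrable and hence belong to $L^2(\R^n)$. By iteration,
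\begin{equation}\label{riesz}
v_k=\sum_{l\le k}T_{k,l}\,\nu_l .
\end{equation}
The operators $T_j$ preserve integrals, so \eqref{riesz} with $k=N-1$ gives $\sum_l\|\nu_l\|_1=\|v_{N-1}\|_1\le\|f\|_1$. All terms in $\cE(\nu,\nu)$ are nonnegative, and we deduce from \eqref{riesz} that
\begin{equation}\label{nu}
\cE(\nu,\nu)\le2\sum_k\langle\nu_k,v_k\rangle\le2\lambda\|f\|_1 .
\end{equation}

The set $E=\{M_{\cR}f>\lambda\}$ has finite measure, by \eqref{sub}. Split it into disjoint measurable sets $E_k$ such that $A_{s_k}f>\lambda$ in $E_k$, and let $h_k=\chi_{E_k}$. Since $v_k=\lambda$ in $E_k$, formula \eqref{riesz} and positivity yield
\[
\lambda|E|=\sum_k\langle h_k,v_k\rangle\le\cE(h,\nu).
\]
Combining this with \eqref{CS}, Lemma \ref{energy} and \eqref{nu}, we arrive at
\[
\lambda^2|E|^2\lesssim\log(2N)\,|E|\;\lambda\|f\|_1 .
\]
Hence $\lambda|E|\lesssim\log(2N)\|f\|_1$. Proposition \ref{chain} is proved, and with it Theorems \ref{thm1} and \ref{thm2}. \qed

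\end{document}
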